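# Finite-time blow-up for classical solutions of the inviscid SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compactly supported datum in $C^{1,\alpha}(\mathbb R^2)$, smooth away from one point, whose unique classical solution of the inviscid surface quasi-geostrophic equation becomes singular in finite time. There is no force and no boundary. The datum is a sum of disjoint, stable, nearly straight fronts. We reduce their interaction to a control problem for paths in $SL_2(\mathbb R)$, and we solve that problem with a self-reproducing family of paths.

## 1. Introduction

The inviscid surface quasi-geostrophic (SQG) equation is
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta,\qquad x\in\mathbb R^2. \tag{1.1}$$
The opposite sign convention for $u$ corresponds to replacing $\theta$ by $-\theta$. The equation is locally well posed in $H^3$, with persistence of higher regularity [5], and in $C^{1,\alpha}\cap L^2$ for $0<\alpha<1$ [17]. Since the work of Constantin, Majda and Tabak [5], the central question has been whether its classical solutions can break down.

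**Theorem 1.** *There is $\alpha>0$ with the following property. For every $T_*>0$ there is a datum $\theta_0\in C_c^{1,\alpha}(\mathbb R^2)\cap C^\infty(\mathbb R^2\setminus\{0\})$ whose solution of (1.1) belongs to $C([0,T_*);C^{1,\alpha})$, is supported in the unit disc, and satisfies*
$$\lim_{t\uparrow T_*}\|\nabla\theta(t)\|_{L^\infty}=\infty .$$

The exponent $\alpha$ is very small. The datum is not smooth at the origin, and we do not settle the problem for $C^\infty$ data or for $H^s$ data with $s>2$.

### Previous results

To our knowledge, no finite-time singularity was known for finite-energy solutions of (1.1) in any class where the equation is locally well posed. The closest results are the following.

- He and Kiselev [11] found smooth periodic solutions whose $C^2$ norm grows exponentially unless they blow up.
- Singularities are known for infinite-energy solutions and related one-dimensional reductions [3, 12].
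- Singularities are known on the half-plane for modified equations whose velocity is more regular than in (1.1) [14, 19].
- Regularity can be lost instantaneously in spaces where (1.1) is ill posed [4, 6, 13].
- Elgindi and Jeong [10] proved that blow-up for sufficiently regular homogeneous solutions $\theta=rf(t,\varphi)$ would imply blow-up for compactly supported Lipschitz solutions. Stationary homogeneous solutions were constructed by Pascual-Caballo [16] and by Abe, Gómez-Serrano and Jeong [1].

The last line of work motivated this paper, although our construction does not use homogeneous solutions.

For the 3D Euler equations, blow-up in $C^{1,\alpha}$ is due to Elgindi [9]. Blow-up from smooth data has recently been obtained for the Euler and porous media equations [2, 15, 18].

From Córdoba, Martínez-Zoroa and Zheng [8] we take the idea of placing infinitely many separated pieces in the datum. From Córdoba and Martínez-Zoroa [7] we take the idea that each piece sees an almost affine flow. Shear exerted across a gap, studied in coordinates that follow the background flow, also appears in [4]. Our stability estimate for a front is a form of the Rayleigh–Arnold weighted energy estimate.

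### The mechanism

Let $F(t)$ be the deformation gradient along a trajectory. Place next to that trajectory a very small front, initially parallel to a unit vector $v$, with gradient of size $g$. We show that this replaces $F$ by
$$F(t)\Big(I+g\int_0^t\frac{dt'}{|F(t')v|}\;v\otimes v^\perp\Big),$$
up to a small error. The front is almost monotone, so errors grow only polynomially in $\|F\|$. This is what allows Hölder regularity.

A weak front can have a large effect in two ways. If $F$ stretches $v$, the front becomes steep and produces a strong shear. If $F$ contracts $v$ for a while, the integral is large and the front changes the deformation at all later times.

We use many contracting time intervals to make $F$ enormous on a later interval. On that interval we create two strong shears that almost cancel. Their difference produces a new family of contracting intervals, shorter and much more strongly contracting than the old ones. The process is then repeated.

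## 2. Two propositions

### Paths and moves

Write $v^\perp=(-v_2,v_1)$ and $[v,w]=v_1w_2-v_2w_1$. Define the matrix $N_v$ by $N_vw=[v,w]v$. Then $N_v^2=0$, and $v\mapsto N_v/|v|$ is globally Lipschitz. For $G\in SL_2(\mathbb R)$ we have $GN_vG^{-1}=N_{Gv}$ and $\|G^{-1}\|=\|G\|$.

A *path* is a $C^1$ map $F:[0,T]\to SL_2(\mathbb R)$ with $T\le1$. Its *rate* is $M_F=\dot FF^{-1}$. For $v\ne0$ and $g\in\mathbb R$, the *move* $(v,g)$ replaces $F$ by
$$F^+=F\,(I+c(t)N_v),\qquad c(t)=g\int_0^t\frac{dt'}{|F(t')v|}.$$
Equivalently, $F^+(0)=F(0)$ and
$$M_{F^+}=M_F+g\,\frac{N_{Fv}}{|Fv|}. \tag{2.1}$$
The *cost* of the move is $|g||v|$, and its *jump* is $|c(T)||v|^2$. The moves $(v,g)$ and $(v/|v|,g|v|)$ coincide. Moves with $g=0$ are omitted.

### Fronts produce moves

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Fix a smooth nondecreasing $h$ with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. For large $P$ put
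$$L=P^{C_1},\qquad \phi(y)=h(y)\chi(y/P^4),\qquad \Theta(a)=\chi(a_1/L)\phi(a_2),$$
$$\kappa=\frac1\pi\int\frac{\phi(y)}{y^2}\,dy\in[\tfrac1{10},1].$$

Fix $F_*\in SL_2(\mathbb R)$ and triples $(v_j,g_j,P_j)$ with
$$|v_j|=1,\qquad 0<|g_j|\le P_j,\qquad P_*\le P_1\le P_2\le\cdots.$$
Let $L_j,\Theta_j,\kappa_j$ correspond to $P_j$, and let $O_j$ be the rotation with $O_je_1=v_j$. Set $\lambda_j=-g_j/\kappa_j$, $\ell_0=1$ and $\ell_j=\ell_{j-1}L_j^{-C_2}$. Let $\theta^n$ be the smooth solution of (1.1) with datum
$$\theta^n(0,x)=\sum_{j\le n}\lambda_j\ell_j\,\Theta_j\big(\ell_j^{-1}O_j^{-1}F_*^{-1}x\big). \tag{2.2}$$
If $\varphi^n_t$ is its flow, put $F^n(t)=D\varphi_t^n(0)F_*$. In particular $F^0\equiv F_*$.

**Proposition 2.** *There are absolute constants $C_1,C_2,P_*$ with the following property. Let $T\le1$. Suppose that, for each $1\le j\le n$, the solution $\theta^{j-1}$ exists on $[0,T]$ and $\|F^{j-1}\|\le P_j$ there. Then $\theta^n$ exists on $[0,T]$, is supported in the unit disc, and satisfies*
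$$\Big\|M_{F^n}-M_{F^{n-1}}-g_n\frac{N_{F^{n-1}v_n}}{|F^{n-1}v_n|}\Big\|\le \frac1{P_n}, \tag{2.3}$$
$$\|\theta^n(t)\|_{C^{1,\beta}}\le C\sum_{j\le n}|g_j|\,\ell_j^{-\beta}\,\|F^{j-1}(t)\|^2\qquad(0<\beta\le\tfrac12), \tag{2.4}$$
$$\|\nabla\theta^n(t)\|_\infty\ge |g_j|\,|F^{j-1}(t)v_j|-1\qquad(j\le n). \tag{2.5}$$

### Ladders reproduce themselves

For $G\in SL_2(\mathbb R)$ with $\|G\|>1$, let $s(G)$ be its most contracted unit vector, defined up to sign. Then
$$|Gv|^2=\|G\|^2[s(G),v]^2+\|G\|^{-2}(s(G)\cdot v)^2. \tag{2.6}$$
Consequently, if $Q\in SL_2(\mathbb R)$ and $\|Q-I\|\le\frac12$, then
$$|[s(GQ),s(G)]|\le 2\big(\|Q-I\|+\|G\|^{-2}\big). \tag{2.7}$$

Fix $m=10^{11}$. A *$\Lambda$-ladder* for a path $F$ is a family of disjoint intervals $J_i=[t_i,t_i+\Lambda^{-1}]$, called *rungs*, with $t_0<\dots<t_m$ and:

- **(L1)** $\|M_F\|\le\Lambda$ on every rung.
- **(L2)** $\Lambda^{1000}\le\|F(t_i)\|\le\Lambda^{1001}$ for every $i$.
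- **(L3)** The vectors $s_i=s(F(t_i))$ satisfy $|[s_i,s_k]|\ge\Lambda^{-1}$ for $i\ne k$.

The ladder is *strict* if all these inequalities hold with a factor $2$ to spare. We write $\Gamma=J_m$ for the last rung and $\Lambda'=\Lambda^{10^4}$.

**Proposition 3.** *There are absolute constants $n_*,C_0\ge1$ such that the following statements hold for all sufficiently large $\Lambda$.*

**(A)** *Let $F$ have a $\Lambda$-ladder, and restrict $F$ to $[0,T]$ with $T=\max\Gamma$. There is a sequence of at most $n_*$ moves such that:*

1. *Every move has cost at most $\Lambda^{-1}$.*
2. *Every path in the sequence has the form $FQ$, with $\|Q\|\le\Lambda^{C_0}$ on $[0,T]$ and $\|Q-I\|\le\Lambda^{-1}$ on $[0,t_0]$.*
3. *One of the moves, $(v,g)$, is applied to a path $\hat F$ with $|g||\hat Fv|\ge\Lambda$ on $\Gamma$.*
4. *The final path has a strict $\Lambda'$-ladder contained in the interior of $\Gamma$.*

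**(B)** *Some constant path $F_*$ on $[0,\Lambda^{-1}]$ can be turned, by at most $n_*$ moves, into a path with a strict $\Lambda'$-ladder. All costs and all path norms in this sequence are at most $\Lambda^{C_0}$.*

## 3. Proof of Theorem 1

Take $\Lambda_0$ large and put $\Lambda_{k+1}=\Lambda_k'$. We choose the fronts in stages $k=0,1,\dots$. Each stage has at most $n_*$ fronts, all with $P_j=\Lambda_k^{C_3}$, where $C_3$ is fixed below. Stage $0$ uses the matrix $F_*$ and the moves of Proposition 3(B).

At the start of stage $k\ge1$ we assume that the current path $F^n$ has a $\Lambda_k$-ladder with last rung $\Gamma_k$, and that $\|F^n\|\le\Lambda_k^{C_0}$ on $[0,\max\Gamma_k]$. From then on we work on this time interval. We apply Proposition 3(A) to $F^n$, normalize the moves so that $|v_j|=1$, and add the corresponding fronts.

**The true paths follow the planned ones.** Within stage $k$, let $\hat F^j$ be the paths produced by the exact moves. They satisfy $\|\hat F^j\|\le\Lambda_k^{2C_0}$. Put $\epsilon_j=\sup_t\|M_{F^j}-M_{\hat F^j}\|$, which vanishes at the start of the stage. The matrix $E=(\hat F^j)^{-1}F^j$ solves
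$$\dot E=(\hat F^j)^{-1}(M_{F^j}-M_{\hat F^j})\hat F^jE,\qquad E(0)=I.$$
Thus $\|E-I\|\le2\Lambda_k^{4C_0}\epsilon_j$ whenever the right side is at most $1$. By (2.1) and (2.3),
$$\epsilon_j\le\Lambda_k^{8C_0}\epsilon_{j-1}+\Lambda_k^{-C_3}.$$
Choose $C_3$ large in terms of $C_0$ and $n_*$. By induction on $j$, Proposition 2 applies to each new front, and
$$\epsilon_j+\|E-I\|+\|F^j-\hat F^j\|\le\Lambda_{k+1}^{-2}. \tag{3.1}$$
By strictness and (2.7), the last true path of the stage has a $\Lambda_{k+1}$-ladder. Its norm is at most $2\Lambda_k^{2C_0}\le\Lambda_{k+1}^{C_0}$. This closes the induction.

**Regularity before the blow-up time.** Since $\Gamma_{k+1}\subset\operatorname{int}\Gamma_k$, these intervals shrink to a point $T_*>0$ that is interior to each of them.

A front of stage $k$ has $\ell_j\ge\Lambda_k^{-C_4}$, where $C_4=2n_*C_1C_2C_3$. Put $\alpha=1/(4C_4)$. For $k\ge1$, property (A1) gives $|g_j|\ell_j^{-2\alpha}\le\Lambda_k^{-1/2}$. Hence
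$$\sum_j|g_j|\ell_j^{-2\alpha}<\infty.$$

Fix $T<T_*$. For all large $k$, the $\Lambda_k$-ladder lies to the right of $T$. By (A2) and (3.1), stage $k$ then increases the path norms on $[0,T]$ by a factor at most $(1+\Lambda_k^{-1})^2$. So the paths $F^j$ are uniformly bounded on $[0,T]$. By (2.4), the sequence $\theta^n$ is bounded in $L^\infty([0,T];C^{1,2\alpha})$.

The supports lie in the unit disc. The velocities are therefore bounded in the same space, and $\partial_t\theta^n$ is uniformly bounded. A subsequence converges in $C([0,T];C^{1,\alpha})$, for every $T<T_*$, to a classical solution $\theta$ of (1.1). Its datum is the full series (2.2). The supports of the summands shrink to the origin, so the datum is smooth elsewhere.

**Blow-up.** By (A3), (3.1) and (2.5),
$$\|\nabla\theta(t)\|_\infty\ge\Lambda_k-2\qquad\text{for }t\in\Gamma_k,\ t<T_*.$$
Each $\Gamma_k$ is a neighbourhood of $T_*$, so $\|\nabla\theta(t)\|_\infty\to\infty$ as $t\uparrow T_*$. The symmetry $\theta(t,x)\mapsto c\,\theta(ct,x)$ gives any prescribed blow-up time. ∎

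## 4. Proof of Proposition 2

In this section $C$ denotes absolute constants, independent of $P$, $C_1$ and $C_2$. We choose $C_1$ large, then $C_2$, then $P_*$.

### 4.1. One front

For $G\in SL_2(\mathbb R)$ define
$$u_G[f](a)=\frac1{2\pi}\nabla^\perp\!\int\frac{f(a')}{|G(a-a')|}\,da'.$$
This operator has symbol $i\xi^\perp/|G\xi^\perp|$. Its $L^2$ norm is at most $\|G\|$, and each of its components is skew-adjoint. If $\theta(X+\ell Ga)=\ell f(a)$, the velocity generated by $\theta$ at $X+\ell Ga$ is $\ell G\,u_G[f](a)$.

Fix $|\lambda|\le10P$, and put
$$\Omega=[-3L,3L]\times[\tfrac12,3P^4],\qquad \Sigma=[-L,L]\times[-\tfrac18,\tfrac18].$$
Call $(G,b,b^\circ,\vartheta,z)$ *admissible* on $[0,T]$ if the following conditions hold.

- $G$ is a path with $\|G\|\le2P$.
- $b$ and $b^\circ$ are smooth vector fields, $\operatorname{div}b=0$, and $\|b\|_{C^3(\Omega)}+\|b^\circ\|_{C^3(\Sigma)}\le1/L$ at each time.
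- $\vartheta$ is smooth, is supported in $\Omega$, and solves
$$\partial_t\vartheta+V\cdot\nabla\vartheta=0,\qquad V=\lambda u_G[\vartheta]+b,\qquad\vartheta(0)=\Theta. \tag{4.1}$$
- $z(t)\in\Sigma$ solves
$$\dot z=w(t,z),\qquad w=\lambda u_G[\vartheta]+b^\circ,\qquad z(0)=0. \tag{4.2}$$

**Lemma 4.** *(i) For an admissible family, $\operatorname{supp}\vartheta$ and $z$ stay in the interiors of $\Omega$ and $\Sigma$ respectively, and*
$$\|\vartheta-\Theta\|_{H^3}+\Big\|\nabla w(z)+\frac{\lambda\kappa}{|Ge_1|}N_{e_1}\Big\|\le L^{-1/5}.$$

*(ii) Let $\delta$ denote differences between two admissible families with the same $P$ and $\lambda$. Then*
$$\|\delta\vartheta\|_2+|\delta z|+\|\delta(\nabla w(z))\|\le L^C\Delta,$$
*where $\Delta=\sup_t\big(\|\delta G\|+\|\delta b\|_{C^0(\Omega)}+\|\delta b^\circ\|_{C^1(\Sigma)}\big)$.*

**Proof.** *Step 1: the front is almost stationary.* Let $\mathcal H$ be the Hilbert transform and put
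$$\bar u=|Ge_1|^{-1}\chi(a_1/L)\,\mathcal H\phi(a_2)\,e_1 .$$
This field is obtained from $u_G[\Theta]$ by setting $\xi_1=0$ in the symbol. The two symbols differ by at most $P^C|\xi_1/\xi_2|^{3/4}$. Moreover $\hat\Theta=L\hat\chi(L\xi_1)\hat\phi(\xi_2)$ and $|\hat\phi|\le P^C(1+|\xi_2|)^{-10}$. Fourier inversion gives
$$\|\bar u\|_{C^4}\le P^C,\qquad \|u_G[\Theta]-\bar u\|_{C^4}\le P^CL^{-3/4}. \tag{4.3}$$
Each derivative of $\Theta$ or $\bar u$ in $a_1$ gains a factor $1/L$. Since $|\Omega|\le P^CL$, the residual $r=-(\lambda u_G[\Theta]+b)\cdot\nabla\Theta$ satisfies
$$\|r\|_{H^3}\le P^CL^{-1/4}. \tag{4.4}$$

*Step 2: a linear estimate with polynomial loss.* Work on a time interval where $\|\vartheta-\Theta\|_{H^3}\le L^{-1/5}$. Define
$$\mathcal Lf=\partial_tf+V\cdot\nabla f+\lambda u_G[f]\cdot\nabla\Theta.$$
We claim that every smooth $f$ supported in $\Omega$ with $f(0)=0$ satisfies
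$$\sup_t\|f\|_2\le CP^2\sup_t\|\mathcal Lf\|_2. \tag{4.5}$$

Put $\varpi=P^{-4}+\chi(a_1/L)h'(a_2)$ and $\|f\|_*^2=\int f^2/\varpi$. Then
$$C^{-1}\|f\|_2\le\|f\|_*\le P^2\|f\|_2,\qquad \nabla\Theta=\varpi e_2+O(P^{-4}).$$
On $\Omega$ we have $|V_1|\le P^C$ and $|V_2|\le P^CL^{-1/5}$, so $|V\cdot\nabla\varpi|\le\varpi$.

Multiply $\mathcal Lf$ by $f/\varpi$ and integrate. The transport term contributes at most $\|f\|_*^2$. The main part of the nonlocal term is $\lambda\int f\,(u_G[f])_2$, which vanishes by skew-adjointness. The rest of that term is at most
$$C|\lambda|P^{-4}\int\frac{|f||u_G[f]|}{\varpi}\le C|\lambda|P^{-2}\|f\|_*\|u_G[f]\|_2\le C\|f\|_*^2.$$
Thus $\frac d{dt}\|f\|_*\le C\|f\|_*+P^2\|\mathcal Lf\|_2$, which proves (4.5).

*Step 3: derivatives.* Take $f=\vartheta-\Theta$, so that $\mathcal Lf=r$. For $|\beta|\le3$,
$$\mathcal L\partial^\beta f=\partial^\beta r-[\partial^\beta,V\cdot\nabla]f-\lambda\sum_{0<\gamma\le\beta}\binom\beta\gamma u_G[\partial^{\beta-\gamma}f]\cdot\nabla\partial^\gamma\Theta .$$
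Give the multi-index $\beta$ the weight $\beta_1+2\beta_2$. The last sum contains only derivatives of $f$ of smaller weight.

The part of the commutator due to $V-\lambda\bar u$ is at most $P^CL^{-2/5}$ in $L^2$. This follows from (4.3), the bound on $b$, and the usual $H^3$ commutator estimate.

The part due to $\lambda\bar u$ consists of terms $\lambda\,\partial^\gamma\bar u_1\,\partial_1\partial^{\beta-\gamma}f$ with $\gamma\neq0$. If $\gamma_1>0$, the coefficient is $O(P^C/L)$. If $\gamma_1=0$, the derivative of $f$ has order at most $3$ and smaller weight than $\beta$.

Induction on the weight, using (4.4) and (4.5), now gives $\|f\|_{H^3}\le P^CL^{-1/4}$. This improves the assumption of Step 2, so by continuity it holds on all of $[0,T]$.

It follows that $V$ on $\Omega$, and $w$ on $\Sigma$, differ from $\lambda\bar u$ by at most $P^CL^{-1/4}$ in $C^1$. Their trajectories move by at most $P^C$ horizontally and $P^CL^{-1/4}$ vertically. Since $(\mathcal H\phi)'(0)=-\kappa$, this proves (i).

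*Step 4: differences.* Mark the second family by tildes, and take $f=\vartheta-\tilde\vartheta$. Then
$$\mathcal Lf=-\lambda u_G[f]\cdot\nabla(\tilde\vartheta-\Theta)-\big(\lambda(u_G-u_{\tilde G})[\tilde\vartheta]+\delta b\big)\cdot\nabla\tilde\vartheta .$$
The $L^2$ norm of the right side is at most $P^CL^{-1/5}\|f\|_2+L^C\Delta$. Apply (4.5) and absorb the first term to get $\|f\|_2\le L^C\Delta$.

The sets $\Sigma$ and $\Omega$ are at distance $3/8$. The integral formula for $u_G$ therefore gives $\|w\|_{C^2(\Sigma)}\le L^C$ and $\|\delta w\|_{C^1(\Sigma)}\le L^C\Delta$. On $\Sigma$ we have $|\partial_2w_1|\le P^C$, while the other entries of $\nabla w$ are at most $L^{-1/5}$. Gronwall's inequality for $|\delta z_1|+P^C|\delta z_2|$ has a bounded exponent and gives $|\delta z|\le L^C\Delta$. The bound on $\delta(\nabla w(z))$ follows. ∎

### 4.2. Many fronts

Write $\theta^n=\sum_{j\le n}\theta_j$, where $\theta_j$ is the $j$th summand of (2.2) transported by the full flow. Let $u_j$ be the velocity it generates. Put $u_{<j}=\sum_{k<j}u_k$ and $u_{>j}=\sum_{k>j}u_k$. Define
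$$\dot X_j=u_{<j}(X_j),\quad X_j(0)=0,\qquad M_j=\nabla u_{<j}(X_j),$$
$$\dot G_j=M_jG_j,\quad G_j(0)=F_*O_j,\qquad A_j(a)=X_j+\ell_jG_ja .$$
In particular $M_{n+1}=M_{F^n}$.

Define $\vartheta_j$ and $z_j$ by $\theta_j\circ A_j=\lambda_j\ell_j\vartheta_j$ and $X_{j+1}=A_j(z_j)$. They solve (4.1) and (4.2) with
$$b_j^\circ(a)=\ell_j^{-1}G_j^{-1}\big(u_{<j}(A_j(a))-u_{<j}(X_j)-\ell_jM_jG_ja\big),$$
$$b_j=b_j^\circ+\ell_j^{-1}G_j^{-1}\,u_{>j}\circ A_j .$$
Moreover,
$$M_{j+1}=M_j+G_j\nabla w_j(z_j)G_j^{-1}. \tag{4.6}$$

We prove by induction on $n$ that these $n$ families are admissible on $[0,T]$ and that
$$\|G_j-F^{j-1}O_j\|\le8P_j^3\sum_{k=j}^n\frac{\ell_k}{\ell_{j-1}}\le\frac1{L_j}\qquad(j\le n). \tag{4.7}$$
We use a continuity argument. Work on an interval $[0,T']$ where $\theta^n$ exists and, for all $j\le n$,
$$\|G_j\|\le2P_j,\qquad\operatorname{supp}\vartheta_j\subset\Omega_j,\qquad z_j\in\Sigma_j. \tag{4.8}$$

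*The interactions are small.* Let $B_j=[-3L_j,3L_j]^2$, which contains $\Omega_j\cup\Sigma_j$. For $p<q$, $a\in\Omega_p$ and $a'\in B_q$,
$$A_q(a')-A_p(a)=\ell_pG_p(z_p-a)+\sum_{p<i<q}\ell_iG_iz_i+\ell_qG_qa'. \tag{4.9}$$
The first term dominates, and the whole vector has length at least $\ell_p/L_p$. In particular the fronts have disjoint supports. They lie in the unit disc because $X_1=0$ and $\sum_i\ell_iL_i^2<1$.

Let $\mathcal K=\frac1{2\pi}\nabla^\perp|x|^{-1}$. Take $a\in B_j$ if $k<j$, and $a\in\Omega_j$ if $k>j$. Then
$$(\nabla^ru_k)(A_j(a))=\lambda_k\ell_k^3\int(\nabla^r\mathcal K)\big(A_j(a)-A_k(a')\big)\,\vartheta_k(a')\,da'. \tag{4.10}$$
For $r\le3$ this is at most $L_q^C\ell_k^3\ell_p^{-2-r}$, where $p=\min(j,k)$ and $q=\max(j,k)$. Using Taylor's formula for $b_j^\circ$, we obtain
$$\|b_j^\circ\|_{C^3(B_j)}\le L_j^C\frac{\ell_j}{\ell_{j-1}},\qquad \|b_j-b_j^\circ\|_{C^3(\Omega_j)}\le\sum_{k>j}L_k^C\Big(\frac{\ell_k}{\ell_j}\Big)^3. \tag{4.11}$$
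Since $\ell_k/\ell_{k-1}=L_k^{-C_2}$, all the families are admissible on $[0,T']$ when $C_2$ is large.

*The last front barely affects the others.* Let $\delta$ denote the difference between corresponding objects for $\theta^n$ and $\theta^{n-1}$, each in its own coordinates. Put $d_0=0$, $d_n=1$, and
$$d_j=\max_{i\le j}\sup_{t\le T'}\big(\|\delta\vartheta_i\|_2+|\delta z_i|+\|\delta M_{i+1}\|\big)\qquad(0<j<n).$$
Duhamel's formula gives
$$\|\delta G_j\|\le8P_j^3d_{j-1}\qquad(j\le n). \tag{4.12}$$
For $q<n$, the vector (4.9) changes by at most $\ell_pL_q^Cd_q$. Hence (4.10) changes by at most $L_q^C\ell_k^3\ell_p^{-2-r}d_q$. The front $k=n$ occurs in only one of the two solutions, and its contribution obeys the same bound because $d_n=1$. Lemma 4(ii) and (4.6) now give
$$d_j\le L_j^C\Big(d_{j-1}+\frac{\ell_j}{\ell_{j-1}}d_j\Big)+\sum_{j<k\le n}L_k^C\Big(\frac{\ell_k}{\ell_j}\Big)^3d_k\qquad(0<j<n).$$
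Choose $C_2$ so that $L_k^C\ell_k/\ell_{k-1}\le1/8$. Then $y_j=\ell_jd_j$ satisfies
$$y_j\le\frac17y_{j-1}+\frac17\sum_{j<k\le n}\frac{\ell_k}{\ell_j}\,y_k\le\frac27\max_{k\le n}y_k\qquad(0<j<n).$$
The maximum is therefore $y_n=\ell_n$, and
$$d_j\le\ell_n/\ell_j. \tag{4.13}$$

*Conclusion.* For the solution $\theta^{n-1}$, the matrix $G_n$ is exactly $F^{n-1}O_n$. Thus (4.12), (4.13) and the induction hypothesis give (4.7). Together with Lemma 4(i), this strictly improves (4.8) and bounds $\theta^n$ in $H^3$. The solution and the estimates therefore extend to $[0,T]$.

Estimate (2.3) follows from (4.6) with $j=n$, Lemma 4(i), (4.7), and $\|M_n-M_{F^{n-1}}\|\le d_{n-1}$.

Lemma 4(i) and Sobolev embedding give $\|\vartheta_j\|_{C^{1,1/2}}\le C$. Rescaling and using (4.7) gives (2.4).

Finally, choose $a=(0,a_2)$ with $h'(a_2)=1$. Then $\nabla\vartheta_j(a)=e_2+O(L_j^{-1/5})$ and $\nabla\theta^n(A_j(a))=\lambda_jG_j^{-T}\nabla\vartheta_j(a)$. Since $|G_j^{-T}e_2|=|G_je_1|$ and $|\lambda_j|\ge|g_j|$, estimate (2.5) follows from (4.7). ∎

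## 5. Proof of Proposition 3

We use the parameters
$$H=\Lambda^{10},\qquad K=\Lambda^{1000},\qquad\varepsilon=K^{-1/4},$$
$$\Lambda'=K^{10},\qquad K'=(\Lambda')^{1000},\qquad W=(K'/K)^2,\qquad S=W^4.$$
Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are independent of $\Lambda$ and of the path. They may worsen at each step. This is harmless, because the number of steps is bounded by an absolute constant fixed before $\Lambda$ is chosen.

For the current path $F$, write
$$F_\Gamma=F(t_m),\qquad \nu=\|F_\Gamma\|,\qquad\Phi(t)=F(t)F_\Gamma^{-1}\quad(t\in\Gamma).$$
The rungs $J_0,\dots,J_j$, with $j<m$, are *available* if they satisfy (L1)–(L3) up to constant factors. On an available rung $J_i$ we have $|F(t)v|\asymp|F(t_i)v|$ for every $v$. By (2.7), rungs stay available if, on them, $F$ is multiplied on the right by $I+O(\varepsilon)$ and its rate changes by $O(1)$.

We assume nothing about the path between the rungs. The following lemma compensates for this.

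**Lemma 5.** *For $G\in SL_2(\mathbb R)$ and $[v,w]\neq0$,*
$$\int_0^1\frac{dy}{|G(v+yw)|}\le\sqrt{\frac{\pi}{|[v,w]|}}.$$
*Hence, for any path $F$, some $y\in[0,1]$ satisfies $\int_0^T|F(t)(v+yw)|^{-1}dt\le\sqrt{\pi/|[v,w]|}$.*

**Proof.** We have $\int_{\mathbb R}|Gv+yGw|^{-2}dy=\pi/|[v,w]|$. Apply Cauchy–Schwarz, and then Fubini. ∎

### 5.1. Steering

The next lemma uses up three rungs. It changes $F_\Gamma$ by a prescribed shear and leaves $\Phi$ almost unchanged.

**Lemma 6.** *Suppose that $J_0,\dots,J_j$ are available, $j\ge3$, and $\nu\le S^3$. Suppose that, for some $i\in\{j-2,j-1\}$,*
$$\|F(t)\|\lesssim\nu,\qquad |F(t)s_i|\ge\nu/H,\qquad|F(t)s_j|\ge\nu/H\qquad(t\in\Gamma). \tag{5.1}$$
*Let $|c|\le H$. Then an absolutely bounded number of moves, each of cost at most $\Lambda^{-1}$, turns $F$ into $FQ$, where:*

1. *$\|Q\|\lesssim H$ on $[0,T]$ and $Q=I+O(\varepsilon)$ on $[0,t_{j-2}]$. These bounds also hold after each intermediate move.*
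2. *$Q(t_m)=I+cN_{s_j}+O(\varepsilon)$.*
3. *The rungs $J_0,\dots,J_{j-3}$ remain available.*
4. *On $\Gamma$ we have $Q(t)=R(t)Q(t_m)$, with $R(t_m)=I$ and $\|\dot R\|\le\nu^{-2}$.*

**Proof.** Throughout the proof, $F$ denotes the starting path.

*Step 1: a preliminary move.* This move ensures that the direction contracted on $J_j$ is not strongly contracted for long at earlier times.

By Lemma 5, choose $e=s_i+y(\Lambda K)^{-2}s_i^\perp$ with $y\in[0,1]$ such that $q(t)=\int_0^t|Fe|^{-1}$ satisfies $q(T)\lesssim\Lambda K$. On $J_i$ we have $|Fe|\lesssim1/K$. Therefore
$$q(t_j)-q(t)\gtrsim K/\Lambda\qquad(t\le t_{j-2}).$$

Apply the move $(e,g_e)$ with $g_e=\zeta K^{-3/2}$, where $\zeta\in[0,1]$ is to be chosen. Its jump is $O(\Lambda K^{-1/2})$, and it changes the rate by $o(1)$ on the available rungs. Call the new path $\tilde F$, and put
$$v=(I-g_eq(t_j)N_e)s_j=s_j+O(\Lambda K^{-1/2}).$$
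Then
$$\tilde F(t)v=F(t)\big(s_j-\zeta K^{-3/2}(q(t_j)-q(t))[e,s_j]\,e\big).$$
For each $t\le t_{j-2}$, apply the first part of Lemma 5 in the variable $\zeta$. The relevant determinant has size $\gtrsim\Lambda^{-3}K^{-1/2}$. By Fubini we can choose $\zeta$ so that
$$\int_0^{t_{j-2}}|\tilde Fv|^{-1}\,dt\lesssim\Lambda^2K^{1/4}. \tag{5.2}$$

*Step 2: the main move.* Since $\tilde F(t_j)v=F(t_j)s_j$, we have $|\tilde Fv|\lesssim1/K$ on $J_j$. Apply the move $(v,g_v)$ with
$$g_v=c\Big/\int_0^{t_m}|\tilde Fv|^{-1}dt,\qquad\text{so that}\qquad |g_v|\lesssim g_*:=H\Lambda/K.$$
Its shear coefficient is monotone in time and equals $c$ at $t_m$. By (5.2), it is $O(K^{-1/2})$ on $[0,t_{j-2}]$. By (5.1), it changes by $O(g_*H/\nu)$ on $\Gamma$.

*Step 3: cancelling moves.* When a move with vector $v'$ is applied to a path $FQ$, call $Q(t_m)v'$ its *effective vector*. The two moves above have effective vectors $s_i+O(\varepsilon)$ and $s_j+O(\varepsilon)$.

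Fix an absolute integer $N$ with $(H\varepsilon)^N\le S^{-3}$. We treat the two moves in turn. Let $\hat v$ be the effective vector and $g$ the coefficient of the move being treated. We add moves with effective vectors $\hat v+\varepsilon y_l\hat v^\perp$, where $1\le y_l\le N+1$, and with coefficients $g_l=O(|g|)$. Counting the original move as $(y_0,g_0)=(0,g)$, we arrange that
$$\sum_lg_ly_l^k=O(|g|\varepsilon^N)\qquad(0\le k<N). \tag{5.3}$$

This takes $N$ rounds. Suppose the moments in (5.3) are currently $O(\rho)$; initially $\rho=|g|$. By inverting a Vandermonde matrix, choose $N$ coefficients of size $O(\rho)$ that would cancel these moments if placed at $y=1,\dots,N$. Make the corresponding moves one after another, shifting each position $l$ to a point of $[l,l+\varepsilon]$. The new moments are $O(\varepsilon\rho)$.

Choose each shift by Lemma 5, applied to the current path. The matrix $Q(t_m)$ preserves determinants, so the time integral in each move is $O(1/\varepsilon)$. Inductively $\|Q(t_m)\|\lesssim H$. Each added move therefore has a vector of length $O(H)$, cost $O(Hg_*)$, and jump $O(H^2g_*/\varepsilon)=O(K^{-1/2})$. This proves the cost bound and statements 1 and 2.

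*Step 4: the earlier rungs.* On $J_0,\dots,J_{j-3}$ all the paths have norm $O(\Lambda K)$. The preliminary move and its cancelling moves have cost $O(HK^{-3/2})$, so they change the rate there by $o(1)$.

The main move and its cancelling moves have vectors $s_j+O(H\varepsilon)$, because $Q(t_m)^{-1}=I-cN_{s_j}+O(\varepsilon)$ throughout Step 3. By (2.1), each of them adds
$$g_l\Big(\frac{N_{Fs_j}}{|Fs_j|}+O(\Lambda KH\varepsilon)\Big)$$
to the rate. By (5.3) with $k=0$, the sum is $O(g_*\Lambda KH\varepsilon)=o(1)$. This proves statement 3.

*Step 5: the last rung.* List all the moves in order, with effective vectors $\hat v_l$ and coefficients $g_l$. On $\Gamma$, the matrix $R$ is the last term of the recursion
$$R_0=I,\qquad R_l=R_{l-1}\Big(I+g_lN_{\hat v_l}\int_{t_m}^t\frac{dt'}{|FR_{l-1}\hat v_l|}\Big).$$
By (5.1), $|F\hat v_l|\gtrsim\nu/H$. Induction gives $\|R_l-I\|+\|\dot R_l\|\lesssim g_*H/\nu$, and hence
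$$\dot R=\sum_lg_l\frac{N_{\hat v_l}}{|F\hat v_l|}+O(g_*^2H^3\nu^{-2}).$$
Along each of the two segments $w=\hat v+\varepsilon y\hat v^\perp$, $0\le y\le N+1$, the $k$th derivative of $N_w/|Fw|$ in $y$ is $O((H\varepsilon)^kH/\nu)$. Taylor's formula and (5.3) bound the sum by $O(g_*(H\varepsilon)^NH/\nu)$. Both this bound and the error term are $o(\nu^{-2})$, which proves statement 4. ∎

### 5.2. Changing the size of $F_\Gamma$

Let $r_1,r_2$ be the rows of $F_\Gamma$. Let $s$ be the contracted direction of the last available rung, and write $F_\Gamma s=(\xi,\eta)$. We call the path *balanced* if
$$\Lambda^{-3}\lesssim|\xi\eta|\lesssim\Lambda^{-2},\qquad|r_1|\lesssim\Lambda^3|\xi|,\qquad|r_2|\lesssim\Lambda^3|\eta|. \tag{5.4}$$
This condition survives multiplying $F_\Gamma$ on the right by $I+O(H\varepsilon)$ and changing $s$ by $O(\varepsilon)$. Such changes multiply $\xi$ and $\eta$ by $1+o(1)$.

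For $Y\ge1$, put $D_Y=\operatorname{diag}(Y^{1/2},Y^{-1/2})$.

**Lemma 7.** *Let the path be balanced, with more than $3\cdot10^9$ available rungs. Let $Y\ge1$, and suppose that*
$$|\Phi e_1|\asymp1,\qquad|\Phi e_2|\lesssim Y\qquad\text{on }\Gamma. \tag{5.5}$$
*Suppose that $|\xi|$ and a target value $X$ both lie in $[\sqrt{KY},\Lambda^4S^2]$. Then at most $10^9$ applications of Lemma 6 give a balanced path with*
$$X\lesssim|\xi|\lesssim\Lambda^3X.$$
*They replace $\Phi$ by $\Phi D_Y(I+Z)D_Y^{-1}$, where $Z(t_m)=0$ and $\|\dot Z\|\lesssim1/Y$. The rate on $\Gamma$ changes by $O(1)$. The resulting path satisfies (5.5) and*
$$\|F(t)\|\asymp\nu\asymp|r_1|\quad(t\in\Gamma),\qquad\|D_Y^{-1}F_\Gamma\|\lesssim\nu/\sqrt Y. \tag{5.6}$$

**Proof.** Consider one step, assuming (5.4), (5.5) and $\xi^2\gtrsim KY$. Then $Y|r_2|\lesssim\Lambda|\xi|/K$. Together with
$$F(t)v=(r_1\cdot v)\,\Phi e_1+(r_2\cdot v)\,\Phi e_2,$$
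this proves (5.6). It also proves (5.1). Indeed, $|r_1\cdot s_j|\gtrsim\nu/\Lambda^3$ by (5.4), and $|r_1\cdot s_i|\gtrsim\nu/\Lambda$ for at least one $i\in\{j-2,j-1\}$ by (L3).

Lemma 6 therefore applies. It replaces $\Phi$ by
$$\Phi F_\Gamma RF_\Gamma^{-1}=\Phi D_Y(I+Z)D_Y^{-1},\qquad Z=(D_Y^{-1}F_\Gamma)(R-I)(D_Y^{-1}F_\Gamma)^{-1}.$$
By (5.6), $\|\dot Z\|\lesssim1/Y$, and so $\|Z\|\lesssim1/(\Lambda Y)$. Since $\|\Phi D_Y\|\lesssim\sqrt Y$, condition (5.5) persists and the rate changes by $O(1)$.

It remains to choose $c$. Put $s=s_j$, $s^+=s_{j-3}$ and $d=[s,s^+]$, so that $\Lambda^{-1}\lesssim|d|\le1$. By the remark after (5.4), we may ignore the $O(\varepsilon)$ errors in Lemma 6. The matrix $F_\Gamma(I+cN_s)$ sends $s$ to $(\xi,\eta)$, and it sends $s^+$ to
$$(\xi^+,\eta^+)=F_\Gamma s^++cd\,(\xi,\eta),\qquad\text{where}\qquad\xi\eta^+-\eta\xi^+=d .$$

To decrease $|\xi|$, choose $c$ so that $\xi^+=\Lambda^{-2}\xi$. By (5.4), $|c|\lesssim\Lambda^4$, so $|c|\le H$. The determinant identity gives $|\eta^+|\asymp|d/\xi|$. Thus
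$$|\xi^+\eta^+|\asymp\Lambda^{-2}|d|,\qquad\Lambda\lesssim|\eta^+/\eta|\lesssim\Lambda^3.$$
The new rows have lengths $O(\Lambda(|\xi|+|\xi^+|))$ and $O(\Lambda(|\eta|+|\eta^+|))$. Hence the new path is balanced.

To increase $|\xi|$, choose $c$ so that $\eta^+=\Lambda^{-2}\eta$. Condition (5.4) is symmetric in the two rows, so the new path is again balanced, and $\Lambda\lesssim|\xi^+/\xi|\lesssim\Lambda^3$.

Increase $|\xi|$ while $|\xi|<X$, or decrease it while $|\xi|>\Lambda^3X$. Each step changes $|\xi|$ by a factor at least $\Lambda^{1/2}$, and $\Lambda^4S^2\le\Lambda^{2\cdot10^8}$. So $10^9$ steps suffice. The bounds $\xi^2\gtrsim KY$ and $\nu\le S^3$ hold throughout. ∎

### 5.3. The shear profile

For $\beta>1$ and $0\le\sigma\le1$, put
$$\omega_\beta(\sigma)=(\sigma+\beta)\big(1+\log(1+\sigma/\beta)\big).$$
Put $\sigma_l=(l+1)/(m+2)$ for $0\le l\le m$.

**Lemma 8.** *Some finite linear combination $\omega=\sum_i\gamma_i\omega_{\beta_i}$ satisfies*
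$$\omega(\sigma)=O(|\sigma-\sigma_l|^{3000})\quad(0\le l\le m),\qquad\int_{\sigma_l}^{\sigma_{l+1}}\omega=1\quad(0\le l<m).$$

**Proof.** Consider the functionals $f\mapsto f^{(r)}(\sigma_l)$, with $r<3000$, and $f\mapsto\int_{\sigma_l}^{\sigma_{l+1}}f$. They are linearly independent on polynomials, by Hermite interpolation applied to a primitive of $f$. Also
$$\omega_\beta(\sigma)=\beta+2\sigma+\sum_{r\ge2}\frac{(-1)^r\sigma^r}{r(r-1)\beta^{r-1}}.$$
A combination of the functionals that annihilates every $\omega_\beta$ therefore annihilates every monomial, and so is trivial. Hence their values can be prescribed arbitrarily on the span of the $\omega_\beta$. ∎

We fix these $\beta_i$ and $\gamma_i$. They do not depend on $\Lambda$.

### 5.4. Building the new ladder

**Preparation.** Multiplying $F$ on the left by a constant rotation commutes with moves and preserves ladders. By (2.6) and (L3), $|F_\Gamma s_{m-1}|\ge\nu/\Lambda$. Choose the rotation so that $\xi\eta=\Lambda^{-2}$ and $|\xi|\ge|\eta|$. Then $|r_1|\lesssim\Lambda|\xi|$, and $\det F_\Gamma=1$ gives $|r_2|\lesssim\Lambda^2|\eta|$. So the path is balanced.

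Apply Lemma 7 with $Y=1$ and $X=S^2$. Let $A(t)$ denote the resulting $\Phi(t)$. It stays fixed from now on, and $\|A\|\lesssim1$, $\|M_A\|\lesssim\Lambda$. Introduce a new time $\sigma\in[0,1]$ on $\Gamma$ by
$$\sigma(t)=\frac1\tau\int_{t_m}^t\frac{dt'}{|Ae_1|},\qquad\tau=\int_\Gamma\frac{dt}{|Ae_1|}\asymp\Lambda^{-1}.$$
Write every subsequent $\Phi$ as
$$\Phi=A\,D_S\,B(\sigma)\,D_S^{-1},\qquad\mathcal M=(\partial_\sigma B)B^{-1}.$$
Initially $B=I$.

Denote by $\langle w,\gamma\rangle$ the move with $v=F_\Gamma^{-1}D_Sw$ and $g=\gamma\sqrt S/\tau$. It acts by
$$B\mapsto B\Big(I+\gamma N_w\int_0^\sigma\frac{d\sigma'}{|Bw|_{\sigma'}}\Big),\qquad\mathcal M\mapsto\mathcal M+\gamma\frac{N_{Bw}}{|Bw|_\sigma}, \tag{5.7}$$
where
$$|b|_\sigma:=\frac{|AD_Sb|}{\sqrt S\,|Ae_1|}=|b_1|+O(|b|/S).$$

**The sequence of moves.** Put $\mu=W/S=W^{-3}$ and $w_i=(\beta_i,1)$. Perform the following steps. Each displayed move has its own parameter $y\in[0,1]$, chosen by Lemma 5.

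1. Apply $\langle e_1+yS^{-3}e_2,\,1\rangle$.
2. Apply Lemma 7 with $Y=S$ and $X=K\sqrt S$. Then apply $\langle w_i+yW^{-1}e_1,\,\mu\gamma_i\rangle$ for each $i$.
3. Apply Lemma 7 with $Y=S$ and $X=S^2$. Then apply $\langle e_1+yS^{-3}e_2,\,-1\rangle$.
4. Apply Lemma 7 with $Y=W$ and $X=\Lambda K'$.

The four uses of Lemma 7 consume at most $12\cdot10^9$ rungs, so enough rungs are always available. Condition (5.5) is verified below.

**Costs and jumps.** For the displayed moves in steps 1 and 3, (5.4) gives
$$|F_\Gamma^{-1}e_1|=|r_2|\lesssim\Lambda S^{-2},\qquad|F_\Gamma^{-1}e_2|=|r_1|\lesssim\Lambda^6S^2.$$
Hence $|v|\lesssim\Lambda^6S^{-3/2}$ and $|g|\asymp\Lambda\sqrt S$. The time integral given by Lemma 5 is $O(S^{3/2})$.

For the displayed moves in step 2, (5.6) gives $|v|\lesssim\Lambda^6K$. Here $|g|\lesssim\Lambda/W$, and the time integral is $O(\sqrt W)$.

In all cases the cost and the jump are at most $K^{-2}$. These moves therefore preserve availability and balance. Together with Lemma 6, this proves (A1) and (A2). The move in step 1 has $|g||Fv|\asymp\Lambda S$ on $\Gamma$, which proves (A3).

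**The effect on $\Gamma$.** Write $U(p)=I+pN_{e_1}$. After step 1,
$$B=U(\sigma)+O(1/S),\qquad\mathcal M=N_{e_1}+O(1/S).$$
Whenever $B=U(\sigma)+o(1)$, condition (5.5) holds with $Y=S$. Lemma 7 then changes $B$ and $\mathcal M$ by $O(1/S)$.

Since $\mu^2\le\mu/W=1/S$, formula (5.7) shows that after step 2
$$B=U(\sigma)\Big(I+\mu\sum_i\gamma_i\log(1+\sigma/\beta_i)\,N_{w_i}\Big)+O(1/S),$$
$$\mathcal M=N_{e_1}+\mu\sum_i\gamma_i\frac{N_{U(\sigma)w_i}}{\sigma+\beta_i}+O(1/S).$$
The same formulas hold just before the last move of step 3. That move subtracts $N_b/b_1+O(1/S)$ from $\mathcal M$, where $b=Be_1$. Since $N_{w_i}e_1=-w_i$,
$$b=e_1-\mu\sum_i\gamma_i\log(1+\sigma/\beta_i)\,(\sigma+\beta_i,\,1)+O(1/S).$$
The upper right entry of $N_b$ is $b_1^2$. After step 3 we therefore have
$$\mathcal M=O(\mu),\qquad\mathcal M_{12}=\mu\,\omega(\sigma)+O(1/S).$$

Put $p(\sigma)=\int_0^\sigma\omega$. Integrating gives $B=I+O(\mu)$ and $B_{12}=\mu p+O(1/S)$. Conjugation by $D_S$ multiplies the upper right entry by $S$ and the lower left entry by $1/S$. Also $M_F=M_A+\dot\sigma AD_S\mathcal MD_S^{-1}A^{-1}$. Hence, on $\Gamma$,
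$$\Phi=A\,D_W\big(U(p(\sigma))+O(1/W)\big)D_W^{-1},\qquad\|M_F\|\lesssim\Lambda\big(1+W|\omega(\sigma)|\big). \tag{5.8}$$
In particular (5.5) holds with $Y=W$. Step 4 preserves (5.8), and it gives
$$\|F(t)\|\asymp\nu\quad(t\in\Gamma),\qquad\Lambda K'\lesssim\nu\lesssim\Lambda^7K'. \tag{5.9}$$

**The new rungs.** Define $t_l'$ by $\sigma(t_l')=\sigma_l$, and put $J_l'=[t_l',t_l'+1/\Lambda']$. Since $\dot\sigma\asymp\Lambda$, these intervals are disjoint and lie in the interior of $\Gamma$. On them, Lemma 8 gives
$$W|\omega|\lesssim(\Lambda')^{2000}(\Lambda/\Lambda')^{3000}\le1.$$
So $\|M_F\|\lesssim\Lambda$ there, and (L1) holds strictly for $\Lambda'$. Estimate (5.9) gives (L2) strictly.

For $k\ne l$, we have $p(\sigma_k)-p(\sigma_l)=k-l$. Hence (5.8) gives
$$\|F(t_k')F(t_l')^{-1}\|\gtrsim W.$$
Let $s_l'=s(F(t_l'))$. The matrix $F(t_l')^{-1}$ maps an orthonormal basis to $\|F(t'_l)\|\,s'_l$ and $\|F(t'_l)\|^{-1}(s'_l)^\perp$. By (2.6) and (5.9),
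$$\|F(t_k')F(t_l')^{-1}\|\lesssim1+\nu^2\,|[s_k',s_l']|.$$
It follows that
$$|[s_k',s_l']|\gtrsim W/\nu^2\gtrsim\Lambda^{-14}K^{-2}.$$
This is much larger than $1/\Lambda'=K^{-10}$, so (L3) holds strictly. This proves (A4), and with it part (A).

**Part (B).** Take $\Gamma=[0,\Lambda^{-1}]$, $A=I$, and
$$F\equiv F_*=\operatorname{diag}\big(\Lambda K',(\Lambda K')^{-1}\big).$$
Apply only the displayed moves of steps 1–3, with $y=0$, and omit every use of Lemma 7. All costs and path norms are bounded by a fixed power of $\Lambda$. The computation leading to (5.8) is unchanged. Since $\Gamma$ starts at time $0$, we have $F_\Gamma=F_*$ throughout, and so (5.8) implies (5.9). The construction of the new rungs therefore applies. ∎
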